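\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,hyperref}

\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cl}{Claim}

\title{Tight Bounds for Online Multicast Routing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online multicast routing, members join groups one at a time, and each member must be connected at once to the source of its group in an undirected capacitated network. Every group has its own bandwidth, and the goal is to minimize the maximum edge congestion. In 1995, Awerbuch and Azar gave an $O(\log n\log d)$-competitive algorithm for networks with $n$ nodes and groups of size at most $d$, whereas the known lower bound is $\Omega(\log n)$. We close this gap. For deterministic and randomized algorithms alike, the optimal competitive ratio is
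$$\Theta\left(\log n\cdot\min\left\{\log d,\ \frac{\log n}{\log\log n}\right\}\right).$$
When all groups have the same bandwidth, we give a deterministic algorithm with the optimal ratio $O(\log n)$. The deterministic algorithms preprocess the network by finding a fixed point. With randomization, the same ratios are attained in polynomial time.
\end{abstract}

\section{Introduction}

A multicast group sends one stream of data from a source to many receivers. The stream occupies each link of the group's tree once, however many receivers lie behind that link. Receivers subscribe over time, so the tree has to be grown without knowledge of later subscriptions, while other groups compete for the same links. The usual measure of a routing is its \emph{congestion}, the largest ratio of load to capacity on any link.

This problem combines two classical online problems. With one receiver per group it is virtual circuit routing, whose competitive ratio on $n$-node networks is $\Theta(\log n)$~\cite{AAFPW97,BL99,MMVW97}. With a single group of size $d$, and total length as the objective, it is the online Steiner tree problem, whose ratio is $\Theta(\log d)$~\cite{IW91}. Awerbuch and Azar~\cite{AA95} showed that the product $O(\log n\log d)$ is achievable for multicast routing. To our knowledge, this has remained the best upper bound for the general problem, and $\Omega(\log n)$ the best lower bound.

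In undirected networks there is good reason to doubt that the product is needed. If all groups have the same bandwidth, each group can sample one of R\"acke's decomposition trees~\cite{Rac08} and route along it, which gives a randomized $O(\log n)$ ratio. This argument has two limits. It fails if the adversary sees the routes chosen so far, so it gives no deterministic algorithm. It also fails for mixed bandwidths, because a sampled tree may send a large stream over a thin link.

We show that the first limit can be removed and the second cannot, and we determine the optimal competitive ratio for all $n$ and $d$. The product $\log n\log d$ is optimal as long as $d\le n^{1/\log\log n}$. Beyond that point the ratio stops growing with $d$, so the worst case is $\Theta(\log^2 n/\log\log n)$.

\subsection{Problem Definition}

We are given a connected simple undirected graph $G=(V,E)$ with $n$ nodes, $m\ge 2$ edges and capacities $u_e>0$. Each \emph{group} $g$ has a source $s_g\in V$ and a bandwidth $b_g>0$, which are revealed with its first request. A \emph{request} $(g,v)$ makes node $v$ a member of $g$. Requests of different groups may be interleaved. The source and the members are the \emph{terminals} of the group. We ignore requests for nodes that are already terminals. Every group has at most $d$ terminals, where $2\le d\le n$ is known.

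An online algorithm maintains an edge set $A_g$ for each group. It may add (``buy'') edges but never remove them, and after every request $A_g$ must connect all terminals of $g$. The objective is the congestion
$$\max_{e\in E}\ \frac{1}{u_e}\sum_{g:\,e\in A_g} b_g .$$
Requiring $A_g$ to be a tree makes no difference, since one can maintain a growing spanning tree of the component of $s_g$. Let $\opt$ be the least congestion achievable offline. An algorithm is $R$-competitive if its (expected) congestion is at most $R\cdot\opt$ on every input. Randomized algorithms face an oblivious adversary.

A node set $S$ \emph{splits} a group if it contains some but not all of its terminals. We write $\delta_H(S)$ for the set of edges of a graph $H$ with exactly one end in $S$. Logarithms are to base $2$, and $\log m=\Theta(\log n)$.

\subsection{Our Results and Techniques}

Our main results are the following two matching bounds.

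\begin{theorem}\label{thm:upper}
Online multicast routing has a deterministic algorithm with competitive ratio $O\big(\log n\cdot\min\{\log d,\ \log n/\log\log n\}\big)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For all sufficiently large $n$ and all $2\le d\le n$, every randomized algorithm for online multicast routing has competitive ratio $\Omega\big(\log n\cdot\min\{\log d,\ \log n/\log\log n\}\big)$. This holds even if all capacities and bandwidths are integers between $1$ and $n$.
\end{theorem}

The first term of the minimum in Theorem~\ref{thm:upper} is the bound of~\cite{AA95}, and the second term is new. For equal bandwidths we remove the dependence on $d$ altogether.

\begin{theorem}\label{thm:equal}
If all groups have the same bandwidth, there is a deterministic $O(\log n)$-competitive algorithm, for arbitrary capacities. No randomized algorithm has ratio $o(\log n)$.
\end{theorem}

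Our deterministic algorithms use a routing scheme that depends only on the network. We obtain it from a fixed point theorem and do not know how to compute it in polynomial time. Randomization avoids this step.

\begin{theorem}\label{thm:poly}
The upper bounds in Theorems~\ref{thm:upper} and~\ref{thm:equal} are attained by randomized polynomial time algorithms.
\end{theorem}

The upper bound has three steps. First, we sort the groups into bandwidth classes of multiplicative width $\Lambda$ and keep each class off the links that are too thin for it. In effect each link serves $O(\log n/\log\Lambda)$ classes, and each class costs $O(\log n)$. Using a link that is too thin by a factor $\Lambda$ costs only an additive $O(\Lambda\log n)$, once for all classes. Taking $\Lambda=\sqrt{\log n}$ saves the factor $\log\log n$.

Second, we build a fractional routing scheme for each class. R\"acke's trees are a mixture of hierarchies that come from many different metrics. A group has to commit to one of them, and this commitment is what an adaptive adversary exploits. We show that a \emph{single} metric suffices. The levels of its hierarchy can then be sampled independently, and afresh for each request.

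Third, we round the scheme online. A new member climbs the hierarchy until it meets earlier members. Whenever it reaches a new cluster, it reserves capacity for the later members who may connect through that cluster. Each choice is made greedily with respect to an exponential potential that tracks both loads and reservations.

For the lower bound, we take many copies of the diamond graph of~\cite{IW91} and play the halving game of~\cite{ANR95} on the copies. Each round costs the algorithm $\Omega(\log d)$ on the copies still in play. The difficulty is that in an undirected graph, the links that offer a choice of copies in one round let later rounds escape to discarded copies. We block these escapes in two ways. Within a \emph{stage} of $\log\log n$ rounds, each round works at a finer scale of the diamond, far from the earlier links. Between stages we raise the bandwidth so much that the earlier links become too thin. Alternating the two devices allows $\Theta(\log n)$ rounds in a graph with $n$ nodes. Either device alone loses a super-constant factor.

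\subsection{Related Work}

Aspnes et al.~\cite{AAFPW97} gave the $O(\log n)$-competitive algorithm for virtual circuit routing. It uses shortest paths under prices that are exponential in the load, and is analyzed against the final prices. The $\Omega(\log n)$ lower bound for undirected networks is due to Bartal and Leonardi~\cite{BL99} and Maggs et al.~\cite{MMVW97}. Our construction reproves it as a special case. Appendix~\ref{app:greedy} contains a short proof of the bound of Awerbuch and Azar~\cite{AA95} along the lines of~\cite{AAFPW97}.

Oblivious routing with polylogarithmic congestion was introduced by R\"acke~\cite{Rac02} and improved by Harrelson, Hildrum and Rao~\cite{HHR03}. These schemes use one hierarchy and lose more than $\log^2 n$. The optimal $O(\log n)$ bound~\cite{Rac08} uses a mixture of the trees of Fakcharoenphol, Rao and Talwar~\cite{FRT04}. It rests on an exchange between lengths and capacities (see also~\cite{AF09}), which we use too, with Kakutani's theorem in place of the minimax theorem. The idea that one choice of edge weights can replace a mixture also appears in a recent preprint on electrical routing~\cite{SER26}. Our greedy selection rule is the standard online form of the method of pessimistic estimators~\cite{Rag88,BN09}.

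Dehghani et al.~\cite{DEHLRS16} study a single online Steiner forest under degree bounds and edge weights. In the throughput version of multicast routing, capacities are strict and members may be rejected~\cite{AS97,GHP05}. The known bounds for that version also differ by a logarithmic factor, and our results do not address it.

\subsection{Paper Outline}

In \S\ref{sec:classes} we reduce arbitrary bandwidths to bandwidth classes. The fractional scheme is constructed in \S\ref{sec:frac} and rounded in \S\ref{sec:int}. We combine these parts in \S\ref{sec:together}, which proves all the upper bounds. The lower bounds are in \S\ref{sec:lower}.

\section{Reducing Arbitrary Bandwidths to Bandwidth Classes}\label{sec:classes}

For a pair of distinct nodes, let $\beta(s,v)$ be the largest value such that some $s$--$v$ path uses only edges of capacity at least $\beta(s,v)$. Every $s$--$v$ path has an edge of capacity at most $\beta(s,v)$. Hence any request $(g,v)$ shows that $\opt\ge b_g/\beta(s_g,v)$.

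\paragraph{Guessing the optimum.}
Suppose that a deterministic algorithm, given $\lambda$, has congestion at most $R\lambda$ on every input with $\opt\le\lambda$. The usual doubling argument makes it $4R$-competitive. Start with $\lambda=b_g/\beta(s_g,v)$ for the first request. If the algorithm cannot serve a request while keeping the congestion of the current phase at most $R\lambda$, then $\lambda<\opt$. In that case double $\lambda$ and start a new phase with this request, keeping the sources but forgetting earlier members and loads. The last guess is at most $2\,\opt$, and the guesses sum to at most $4\,\opt$. So we may assume that $\lambda$ is given. After dividing all bandwidths by $\lambda$, we have $\opt\le1$.

\paragraph{Subgroups and types.}
Fix a parameter $\Lambda\ge2$. The \emph{scale} of a request $(g,v)$ is the integer $k$ with $m^k\le\beta(s_g,v)<m^{k+1}$. The \emph{subgroup} $(g,k)$ has source $s_g$ and bandwidth $b_g$, and its members are those of $g$ with scale $k$. It suffices to route all subgroups as separate groups.

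For a subgroup $(g,k)$, let $j$ be the integer with $\Lambda^j\le b_g<\Lambda^{j+1}$, and define the threshold
$$\theta=\max\{m^{k-1},\Lambda^j\}.$$
Let $H$ be the component of $s_g$ in the subgraph of edges with $u_e\ge\theta$. We give $H$ the capacities $w_e=\min\{u_e,m^{k+2}\}$. The \emph{type} of the subgroup is $(k,\theta,H)$.

\begin{lemma}\label{lem:types}
Suppose $\opt\le1$. Then the terminals of each subgroup lie in its graph $H$, and the following hold.
\begin{itemize}
\item[(a)] Each subgroup satisfies $b_g\le\Lambda u_f$ for every edge $f$ of its graph $H$.
\item[(b)] For each type $(k,\theta,H)$ and each $S\subseteq V(H)$, the subgroups of this type that are split by $S$ have total bandwidth at most $2w(\delta_H(S))$.
\item[(c)] For each $f\in E$, the sum of $w_f$ over all occurring types whose graph contains $f$ is at most $5\kappa u_f$. Here $\kappa=2+2\log_\Lambda m$ in general, and $\kappa=1$ if all bandwidths are equal.
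\end{itemize}
\end{lemma}

\begin{proof}
A member $v$ of subgroup $(g,k)$ satisfies $b_g\le\beta(s_g,v)$. So $\theta\le\beta(s_g,v)<m^{k+1}$, and a path attaining $\beta(s_g,v)$ lies in $H$. Part (a) follows from $b_g<\Lambda\theta$.

For (b), note that a group has at most one subgroup of the given type. We may assume that $S$ splits some subgroup of this type. Then $S$ separates its source from one of its members, so the path just mentioned crosses $S$, and $w(\delta_H(S))\ge m^k$.

Suppose first that $\delta_H(S)$ has an edge with $u_e>m^{k+2}$, so that $w(\delta_H(S))\ge m^{k+2}$. In the optimal solution, every group with a member of scale $k$ uses an edge of capacity less than $m^{k+1}$. These groups therefore have total bandwidth at most $m^{k+2}$, which proves (b) in this case.

Otherwise $w=u$ on $\delta_H(S)$. The optimal solution routes each group with a split subgroup over an edge of $\delta_G(S)$. Such an edge either lies in $\delta_H(S)$ or has capacity less than $\theta$. If $\theta>m^{k-1}$, all groups of this type have $b_g\ge\theta$ and cannot use edges of the second kind. If $\theta=m^{k-1}$, edges of the second kind have total capacity at most $m^k\le w(\delta_H(S))$. Either way (b) follows.

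For (c), a threshold at scale $k$ is $m^{k-1}$ or a power of $\Lambda$ between $m^{k-1}$ and $m^{k+1}$, and it is determined by $k$ and the bandwidth. So at most $\kappa$ thresholds occur at each scale. Given $k$ and $\theta$, at most one component contains $f$, and only if $m^{k-1}\le u_f$. Finally,
$$\sum_{k:\ m^{k-1}\le u_f}\min\{u_f,m^{k+2}\}\le 3u_f+2u_f,$$
where we bound the three largest terms by $u_f$ and the others by a geometric series.
\end{proof}

\section{Fractional Routing Scheme}\label{sec:frac}

Fix a connected graph $H$ with at least two and at most $n$ nodes, and with capacities $w$. For every nonempty set $C\subseteq V(H)$, fix a \emph{center} in $C$. A \emph{fractional partition} assigns weights $p(C)\ge0$ to the nonempty sets so that $\sum_{C\ni v}p(C)=1$ for every node $v$. Sets of positive weight are \emph{clusters}. For a family $\cN$ of sets, $p(\cN)$ denotes its total weight. A \emph{scheme} of height $h$ consists of:
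\begin{itemize}
\item fractional partitions $p_0,\dots,p_h$, where $p_0$ gives weight one to each singleton and $p_h$ gives weight one to $V(H)$;
\item for all nonempty $C,C'$, a distribution $\phi_{C,C'}$ on the simple paths of $H$ from the center of $C$ to the center of $C'$.
\end{itemize}
Let $\phi_{C,C'}(f)$ be the probability that such a path contains edge $f$. The \emph{fractional load} on $f$ of a group $g$ with terminals in $H$ is
\begin{equation}\label{eq:x}
x_g(f)=\sum_{i=1}^h\ \sum_{C,C':\ C\cap C'\text{ splits }g}p_{i-1}(C)\,p_i(C')\,\phi_{C,C'}(f).
\end{equation}
To bound the total fractional load we use the quantity
\begin{equation}\label{eq:L}
L_f=\sum_{i=1}^h\ \sum_{C,C'}p_{i-1}(C)\,p_i(C')\,w(\delta_H(C\cap C'))\,\phi_{C,C'}(f).
\end{equation}
Consecutive levels enter these formulas through a product. This is what will let us sample them independently. It also means that $L_f$ is not linear in the scheme, so we cannot simply average schemes.

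We need the theorem of Fakcharoenphol, Rao and Talwar in the following form, which is their hierarchical decomposition up to a shift of the level index.

\begin{lemma}[\cite{FRT04}]\label{lem:frt}
There is $\alpha=O(\log n)$ with the following property. Take any metric on at most $n$ points whose nonzero distances lie in $[2,2^h]$. There are random partitions $P_0,\dots,P_h$ such that $P_0$ consists of singletons, $P_h$ has one part, every part of $P_i$ has diameter at most $2^i$, and for all points $v,v'$,
$$\sum_{i=0}^h 2^i\,\Pr[P_i\text{ separates $v$ from $v'$}]\le\alpha\cdot\dist(v,v').$$
\end{lemma}

\begin{theorem}\label{thm:scheme}
There is a scheme with $L_f\le24\alpha\,w_f$ for every edge $f$ of $H$.
\end{theorem}

\begin{proof}
Let $m_H$ be the number of edges of $H$. The claim is invariant under scaling $w$, so assume $w_e\le1/(2m_H)$ for all $e$. For a probability vector $q$ on the edges, define lengths
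$$c_e=\frac{q_e+1/m_H}{w_e},$$
and let $\dist_q$ be the shortest path metric for these lengths. Note that $\sum_e w_ec_e=2$ and $c_e\ge2$. Fix $h$ so large that all these metrics have diameter at most $2^h$. The schemes of height $h$ form a compact convex subset of a Euclidean space.

For an edge $e=vv'$, let $\sigma_i(e)=p_i(\{C: v\in C,\ v'\notin C\})$. This is symmetric in $v$ and $v'$, because each node is covered with total weight one. Call a scheme \emph{adapted} to $q$ if
\begin{itemize}
\item[(i)] every cluster of $p_i$ has diameter at most $2^i$ in $\dist_q$;
\item[(ii)] $\sum_{i=0}^h2^i\sigma_i(e)\le\alpha c_e$ for every edge $e$;
\item[(iii)] every $\phi_{C,C'}$ is supported on shortest paths for the lengths $c$.
\end{itemize}
Adapted schemes exist: take $p_i(C)=\Pr[C\in P_i]$ in Lemma~\ref{lem:frt}. For fixed $q$ they form a convex set. The set of adapted pairs is closed. Indeed, a cluster or path with positive weight in a limit has positive weight eventually, and $c$ and $\dist_q$ are continuous in $q$.

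Call $q$ a \emph{best response} to a scheme if it maximizes $\sum_f q_fL_f/w_f$. Since $L$ is continuous in the scheme, the best responses form nonempty convex sets, and this correspondence also has a closed graph. By Kakutani's fixed point theorem~\cite{Kak41}, there are a vector $q$ and a scheme such that the scheme is adapted to $q$ and $q$ is a best response to the scheme. For this pair,
\begin{equation}\label{eq:best}
\max_f\frac{L_f}{w_f}=\sum_f\frac{q_fL_f}{w_f}\le\sum_f c_fL_f .
\end{equation}

It remains to bound the last sum. A nonzero term at level $i$ of \eqref{eq:L} has $C\cap C'\neq\emptyset$. By (i) the two centers are within distance $2^{i-1}+2^i$, so (iii) gives $\sum_f c_f\phi_{C,C'}(f)\le2^{i+1}$. Next fix an edge $e=vv'$. The pairs $(C,C')$ with $v\in C\cap C'$ have total product weight one. Among them, those with $v'\notin C\cap C'$ have weight at most $\sigma_{i-1}(e)+\sigma_i(e)$. The same holds with $v$ and $v'$ exchanged. Using (ii),
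$$\sum_f c_fL_f\le\sum_e w_e\sum_{i=1}^h2^{i+2}\big(\sigma_{i-1}(e)+\sigma_i(e)\big)\le12\sum_e w_e\sum_{i=0}^h2^i\sigma_i(e)\le12\alpha\sum_e w_ec_e=24\alpha .$$
Together with \eqref{eq:best}, this proves the theorem.
\end{proof}

By continuity, some scheme with rational weights satisfies $L_f\le25\alpha\,w_f$, and one can be found by exhaustive search.

\section{Integer Online Algorithm}\label{sec:int}

We now turn fractional loads into actual routes. Different groups may use different schemes.

\begin{theorem}\label{thm:round}
Suppose each group $g$ comes with a scheme on a connected subgraph $H_g$ of $G$ that contains all its terminals, and that $b_g\le\Lambda u_f$ for every edge $f$ of $H_g$. There is a deterministic online algorithm whose congestion on each edge $f$ is at most
$$\frac{32}{u_f}\sum_g b_g\,x_g(f)+12\Lambda\log(2m).$$
\end{theorem}

The algorithm is described in terms of \emph{lotteries}. A lottery is a finite distribution over outcomes, each of which carries a nonnegative vector. We never sample a lottery. Its outcome is selected by the following rule.

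\begin{lemma}\label{lem:greedy}
Suppose lotteries with vectors in $[0,W]^N$ arrive online, each possibly depending on the earlier outcomes. There is a deterministic rule for selecting outcomes such that at all times
$$y_j\le2\bar y_j+W\log N\qquad\text{for all }j\in[N],$$
where $y$ is the sum of the selected vectors and $\bar y$ is the sum of the means of the lotteries.
\end{lemma}

\begin{proof}
Select the outcome that minimizes the new value of $\Phi=\sum_j2^{(y_j-2\bar y_j)/W}$. A random variable $a\in[0,1]$ satisfies
\begin{equation}\label{eq:mgf}
\E[2^a]\le1+\E[a]\le2^{2\E[a]} .
\end{equation}
So a random outcome would not increase $\Phi$ in expectation, and the selected outcome does not increase it. Thus $\Phi\le N$ throughout.
\end{proof}

\subsection{The Algorithm}

Fix a group with source $s$ and bandwidth $b$. Let $\cC_i(v)$ be the family of clusters of $p_i$ that contain $v$, so $p_i(\cC_i(v))=1$. We regard clusters at different levels as distinct, even when they are equal as sets. At any time, each cluster is either \emph{free} or has an \emph{owner}, which is a terminal inside it. Initially $s$ owns all clusters that contain it, and all other clusters are free.

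A terminal $z$ may also hold one \emph{token} $\tau_i(z)\in\cC_i(z)$ at level $i$. The center of a token is always connected to $z$ by edges already bought. To \emph{take a token at level $i$ from a family $\cN\subseteq\cC_i(z)$} means to pose the following lottery. Choose $C\in\cN$ with probability $p_i(C)/p_i(\cN)$ and set $\tau_i(z)=C$. If $i\ge1$, also choose a path from $\phi_{\tau_{i-1}(z),C}$ and buy it.

When a new member $v$ arrives, do the following for $i=0,1,2,\dots$
\begin{enumerate}
\item Let $\cN$ be the family of free clusters in $\cC_i(v)$.
\item \emph{Climb.} If $p_i(\cN)>1/2$, then $v$ takes a token at level $i$ from $\cN$. If $s$ has no token at level $i$ yet, then $s$ takes one from $\cC_i(s)\setminus\cC_i(v)$.
\item \emph{Join.} If $p_i(\cN)\le1/2$, pose the following lottery. Choose $C'\in\cC_i(v)\setminus\cN$ with probability proportional to $p_i(C')$, and let $z$ be its owner. Choose a path from $\phi_{\tau_{i-1}(v),C'}$ and a path from $\phi_{\tau_{i-1}(z),C'}$, and buy both.
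\item Make $v$ the owner of every cluster in $\cC_i(v)$. If $v$ joined at this level, stop.
\end{enumerate}

The procedure is well defined. Member $v$ climbs at level $0$, since $\{v\}$ is free. It joins by level $h$ at the latest, since $V(H_g)$ is never free. When $v$ reaches a level $i\ge1$, both $v$ and $s$ hold tokens at level $i-1$. So does every other owner of a level-$i$ cluster, because it reached level $i$ earlier. Finally, free clusters do not contain $s$. So whenever $v$ climbs,
\begin{equation}\label{eq:source}
p_i\big(\cC_i(s)\setminus\cC_i(v)\big)=p_i\big(\cC_i(v)\setminus\cC_i(s)\big)\ge p_i(\cN)>1/2 .
\end{equation}
The join connects $v$ to an earlier terminal $z$. By induction, all terminals are connected to $s$.

It remains to specify the vectors of the outcomes. When terminal $z$ takes a token $C$ at level $i$ (necessarily $i<h$), it makes the \emph{reservation}
\begin{equation}\label{eq:res}
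r_{i,z,C}(f)=4\sum_{C'\in\cC_{i+1}(z)}p_{i+1}(C')\,\phi_{C,C'}(f)\ \le\ 4 .
\end{equation}
Each outcome has two coordinates for every $f\in E$. Its \emph{load coordinate} is $b/u_f$ times the number of paths through $f$ that it buys. Its \emph{reservation coordinate} is $b/u_f$ times its reservation on $f$, and is zero for a join. These vectors lie in $[0,4\Lambda]^{2m}$. The lotteries of all groups are resolved by one common copy of the rule in Lemma~\ref{lem:greedy}.

\subsection{Analysis}

Fix an edge $f$. Let $Y$ and $Z$ be the sums of its load and reservation coordinates over all selected outcomes. Let $\bar Y$ and $\bar Z$ be the corresponding sums of means. The congestion of $f$ is at most $Y$. The next two claims hold however the outcomes are selected. Both use that, by the thresholds in the algorithm and by \eqref{eq:source}, a lottery at level $i$ gives each cluster $C$ probability at most $2p_i(C)$.

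\begin{cl}\label{cl:load}
$\bar Y\le Z$.
\end{cl}

\begin{proof}
Every path in a lottery starts at a token $C=\tau_i(z)$ that has already been selected. It is drawn from $\phi_{C,C'}$ for some $C'\in\cC_{i+1}(z)$. Fix such a token and such a cluster $C'$. The pair can occur in at most two lotteries.

The first is the one lottery, if any, in which $z$ itself takes a token or joins at level $i+1$. The second is a join by another member at level $i+1$, at a time when $z$ owns $C'$ and $C'$ is one of the options. There is at most one such join. Indeed, that member becomes the owner of $C'$ in Step~4 whichever option is selected, and $z$ never regains it.

In each of the two lotteries, $C'$ has probability at most $2p_{i+1}(C')$. Summing over $C'$, the paths that start at this token contribute at most $(b/u_f)\,r_{i,z,C}(f)$ to $\bar Y$. This is the token's contribution to $Z$.
\end{proof}

\begin{cl}\label{cl:res}
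$\bar Z\le\frac{8}{u_f}\sum_g b_g\,x_g(f)$.
\end{cl}

\begin{proof}
Fix a group $g$ and a level $i$. For each terminal $z$ with a token at level $i$, let $\cN(z)$ be the family it was taken from. For a member $z$, the clusters of $\cN(z)$ were free just before $z$ reached level $i$ and are never free afterwards. They also avoid $s$, whereas the clusters of $\cN(s)$ contain $s$. Hence the families $\cN(z)$ are pairwise disjoint.

Every $C\in\cN(z)$ contains $z$ and misses another terminal. If $z$ is a member, $C$ misses $s$. If $z=s$, it misses the member whose climb made $s$ take the token. So $C\cap C'$ splits $g$ for every $C'\in\cC_{i+1}(z)$. By \eqref{eq:res}, the means of the reservations at level $i$ add up to at most
$$\sum_z\sum_{C\in\cN(z)}2p_i(C)\,r_{i,z,C}(f)\ \le\ 8\sum_{C,C':\ C\cap C'\text{ splits }g}p_i(C)\,p_{i+1}(C')\,\phi_{C,C'}(f).$$
Multiply by $b_g/u_f$, sum over $i$ and $g$, and use \eqref{eq:x}.
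\end{proof}

Lemma~\ref{lem:greedy} gives $Y\le2\bar Y+4\Lambda\log(2m)$ and $Z\le2\bar Z+4\Lambda\log(2m)$. By Claim~\ref{cl:load},
$$Y\le2Z+4\Lambda\log(2m)\le4\bar Z+12\Lambda\log(2m).$$
Theorem~\ref{thm:round} now follows from Claim~\ref{cl:res}.

\section{Application to Multicast Routing}\label{sec:together}

Assume $\opt\le1$, as in \S\ref{sec:classes}. For each type $(k,\theta,H)$, fix the scheme that Theorem~\ref{thm:scheme} provides for $H$ with its capacities $w$. Run the algorithm of Theorem~\ref{thm:round} on the subgroups, each with the scheme of its type. The hypothesis of that theorem holds by Lemma~\ref{lem:types}(a).

Compare \eqref{eq:x} with \eqref{eq:L}, and apply Lemma~\ref{lem:types}(b) to each set $S=C\cap C'$. The subgroups $g$ of any one type satisfy
$$\sum_g b_g\,x_g(f)\le2L_f\le48\alpha\,w_f .$$
By Lemma~\ref{lem:types}(c), the sum over all subgroups is at most $240\alpha\kappa\,u_f$. So Theorem~\ref{thm:round} bounds the congestion by
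\begin{equation}\label{eq:final}
O\big((\kappa+\Lambda)\log n\big).
\end{equation}

If all bandwidths are equal, take $\Lambda=2$. Then $\kappa=1$, and we obtain the upper bound in Theorem~\ref{thm:equal}. In general, take $\Lambda=\max\{2,\sqrt{\log n}\}$. Then $\kappa=O(\log n/\log\log n)$, and \eqref{eq:final} is $O(\log^2n/\log\log n)$. We use this algorithm if $\log d>\log n/\log\log n$. Otherwise we use the $O(\log n\log d)$-competitive algorithm of Awerbuch and Azar (Appendix~\ref{app:greedy}). This proves Theorem~\ref{thm:upper}.

\subsection{Polynomial Time Algorithm}

The algorithm in Appendix~\ref{app:greedy} runs in polynomial time. To prove Theorem~\ref{thm:poly}, it therefore suffices to attain \eqref{eq:final} in randomized polynomial time. We replace \S\ref{sec:frac} and \S\ref{sec:int} by R\"acke's theorem.

A \emph{decomposition tree} of $H$ is a tree whose leaves are the nodes of $H$. Each tree edge $t$ is assigned a path $\Pi_t$ of $H$, so that the paths along the tree route between two leaves form a walk between those nodes. Let $S_t$ be the set of leaves on one side of $t$. R\"acke~\cite{Rac08} computes in polynomial time a distribution over polynomially many decomposition trees such that, for every edge $f$,
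$$\E\Big[\sum_{t:\,f\in\Pi_t}w(\delta_H(S_t))\Big]\le O(\log n)\cdot w_f .$$

We compute one such distribution for each type. Each subgroup samples one tree independently, and buys $\Pi_t$ as soon as $S_t$ splits it. This connects its terminals.

We guess the optimum as before, but with a test that does not depend on the random choices. With bandwidths divided by $\lambda$, a phase ends when a request has $b_g>\beta(s_g,v)$, or would violate the inequality of Lemma~\ref{lem:types}(b) for a set $S_t$ in one of the trees. Either event shows that $\lambda<\opt$. Within a phase, part (b) holds for all the sets $S_t$. Parts (a) and (c) hold as well, since their proofs only use $b_g\le\beta(s_g,v)$.

Hence the congestion $Y_f$ that a phase puts on edge $f$ has mean at most some $\mu=O(\kappa\log n)$. It is a sum of independent terms in $[0,\Lambda]$, one per subgroup. By \eqref{eq:mgf} we have $\E[2^{Y_f/\Lambda}]\le2^{2\mu/\Lambda}$. Summing over $f$ and using Jensen's inequality gives $\E[\max_fY_f]\le2\mu+\Lambda\log m$. This is \eqref{eq:final}, and summing over the phases proves Theorem~\ref{thm:poly}.

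\section{Lower Bounds}\label{sec:lower}

Both lower bounds follow from one construction.

\begin{theorem}\label{thm:construction}
Let $D,K,P$ be positive integers, and put $T=KP$, $h=KD$ and $M=TD$. There are a network with at most $2\cdot4^T16^hM^P$ nodes and a distribution on inputs with the following properties.
\begin{itemize}
\item Every group has $2^D$ terminals.
\item All capacities and bandwidths lie in $\{1,M,\dots,M^{P-1}\}$.
\item Every input has $\opt\le1$.
\item Every deterministic online algorithm has expected congestion at least $TD/9$.
\end{itemize}
\end{theorem}

\paragraph{Diamonds.}
The graph $F_0$ is a single edge, whose ends have \emph{depth} $0$. To obtain $F_{j+1}$ from $F_j$, replace every edge by two paths of length two, called its branches $0$ and $1$. The new middle vertices have depth $j+1$. We use $F=F_h$, which has $4^h$ edges and at most $4^h$ vertices.

Each of the $4^j$ edges of $F_j$ turns into a subgraph of $F$, called a \emph{segment of depth $j$}. Its two ends have depth at most $j$ and are at distance $2^{h-j}$ in the segment. Its other vertices are \emph{interior}. They have depth greater than $j$, and all their edges lie in the segment.

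Within a segment $Q$ of depth $j$, every edge has a \emph{label} in $\{0,1\}^{h-j}$, which lists the branches taken in the successive replacements. The edges with a given label form a path between the ends of $Q$, called a \emph{lane}. The lanes partition the edges of $Q$. A lane contains $2^{\ell-1}$ vertices of depth $j+\ell$, and they depend only on the first $\ell$ bits of its label.

\paragraph{The network.}
The \emph{core} consists of disjoint copies $F^y$ of $F$, one for each $y\in\{0,1\}^T$. Core edges have capacity $U=M^{P-1}$.

There are $T$ \emph{rounds} $t=0,\dots,T-1$. Write $t=pK+k$ with $0\le k<K$. Round $t$ belongs to \emph{stage} $p$ and has bandwidth $b_t=M^p$. For each round $t$ and each prefix $\sigma\in\{0,1\}^t$, a \emph{slot} of $(t,\sigma)$ is a triple $(Q,\mu,r)$, where
\begin{itemize}
\item $Q$ is a segment of depth $kD$,
\item $\mu\in\{0,1\}^{h-kD}$ is a label, and
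\item $r$ is an integer with $1\le r\le2^{T-t-1}U/b_t$.
\end{itemize}
For each such slot and each vertex $x$ of $Q$ of depth at most $(k+1)D$, we add a new node, called a \emph{port at $x$}. It is joined to the copy of $x$ in every $F^y$ such that $y$ extends $\sigma$. These \emph{port edges} have capacity $b_t$.

The graph is simple and connected. There are fewer than $2^T$ pairs $(t,\sigma)$. Each has at most $4^h2^TU$ slots, and each slot has at most $4^h$ ports. The core has at most $2^T4^h$ nodes. This gives the stated size.

\paragraph{The input.}
Choose $y^*\in\{0,1\}^T$ and $\xi_0,\dots,\xi_{T-1}\in\{0,1\}^D$ uniformly and independently. In round $t$, let $\sigma$ consist of the first $t$ bits of $y^*$. Every slot $(Q,\mu,r)$ of $(t,\sigma)$ starts one group of bandwidth $b_t$. The \emph{lane of the group} is the lane of $Q$ whose label is obtained by adding $\xi_t$ to the first $D$ bits of $\mu$, modulo $2$.

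The source of the group is the slot's port at a fixed end of $Q$. The round has $D$ \emph{steps}. In step $\ell=1,\dots,D$, every group of the round is joined by its slot's ports at the vertices of depth $kD+\ell$ on its lane. So each group has $2^D$ terminals. The input up to the end of step $\ell$ is determined by $\sigma$, by $\xi_0,\dots,\xi_{t-1}$, and by the first $\ell$ bits of $\xi_t$.

\begin{cl}\label{cl:opt}
Every input has $\opt\le1$.
\end{cl}

\begin{proof}
Round $t$ uses the $2^{T-t-1}$ copies $F^y$ for which $y$ agrees with $y^*$ in the first $t$ bits and differs in the next one. Different rounds thus use different copies. Assign $U/b_t$ values of $r$ to each of these copies. The group of slot $(Q,\mu,r)$ uses its lane in the copy assigned to $r$, together with the port edges from its terminals to that copy.

For fixed $r$, as $Q$ and $\mu$ vary, the lanes partition the edges of $F$. So each core edge carries load at most $U$. Each port edge carries at most one group, whose bandwidth equals its capacity.
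\end{proof}

Now fix a deterministic algorithm. Say that it \emph{overloads} when it routes a group over a port edge of an earlier stage. This causes congestion at least $M$. Let $\rho$ be the probability that it ever overloads.

Consider the group $g$ of slot $(Q,\mu,r)$ in round $t=pK+k$. Let $B_\ell$ be the set of core edges in $A_g$ at the end of step $\ell$ that satisfy three conditions:
\begin{itemize}
\item they lie in some $F^y$ with $y$ extending $\sigma$;
\item they are copies of edges of $Q$;
\item their labels agree with the lane of $g$ in the first $\ell$ bits.
\end{itemize}

\begin{cl}\label{cl:step}
If the algorithm has not overloaded by the end of step $\ell$, then $|B_\ell|\ge2^{h-kD-1}$.
\end{cl}

\begin{proof}
Let $\Omega$ consist of the following nodes, for all interior vertices $x$ of $Q$: the copies of $x$ in the graphs $F^y$ with $y$ extending $\sigma$, and the ports at $x$ of all pairs $(t',\sigma')$ with $t'\ge t$ and $\sigma'$ extending $\sigma$. The members of $g$ lie in $\Omega$ and its source does not.

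We first show that no port edge of $A_g$ leaves $\Omega$. All neighbors of a port in $\Omega$ lie in $\Omega$. Conversely, take a port edge of $A_g$ whose core end lies in $\Omega$ and is the copy of $x$ in $F^y$. Let its port belong to $(t',\sigma')$, where $t'=p'K+k'$. We have $p'\ge p$, since there has been no overload. If $t'<t$, then $p'=p$ and $k'<k$. In that case $x$ has depth at most $(k'+1)D\le kD$, which is impossible for an interior vertex of $Q$. So $t'\ge t$. As $\sigma$ and $\sigma'$ are both prefixes of $y$, the port lies in $\Omega$.

Let $x$ be a vertex of depth $kD+\ell$ on the lane of $g$. Follow a path of $A_g$ from the member at $x$ toward the source until it first leaves $\Omega$. It leaves by a core edge, so it arrives at a copy of an end of $Q$. Contracting the port edges and identifying the copies turns this part of the path into a walk in $Q$ from $x$ to an end of $Q$.

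The vertex $x$ is the common end of two segments of depth $kD+\ell$, which contain all its edges. The walk must cross one of them from end to end, so it uses at least $2^{h-kD-\ell}$ distinct edges of these two segments. Their labels agree with the lane in the first $\ell$ bits, so each of them comes from an edge of $B_\ell$. There are $2^{\ell-1}$ choices of $x$, and their pairs of segments are edge-disjoint. The claim follows.
\end{proof}

\begin{cl}\label{cl:round}
At the end of round $t$, the expected number of core edges of $A_g$ in copies extending $\sigma$ is at least $(1-\rho)\,D\,2^{h-kD}/4$.
\end{cl}

\begin{proof}
Claim~\ref{cl:step} gives $\E|B_\ell|\ge(1-\rho)2^{h-kD-1}$. For $\ell<D$, let $B'_\ell$ consist of the edges of $B_\ell$ whose label differs from the lane of $g$ in bit $\ell+1$. That bit of the lane is uniform and independent of the run up to the end of step $\ell$. So $\E|B'_\ell|=\E|B_\ell|/2$. Put $B'_D=B_D$. The sets $B'_1,\dots,B'_D$ are disjoint, because $B'_\ell$ disagrees with the lane in bit $\ell+1$ while the later sets agree there. Summing over $\ell$ proves the claim.
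\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
The groups of round $t$ have total bandwidth $4^{kD}\cdot2^{h-kD}\cdot2^{T-t-1}U$. By Claim~\ref{cl:round}, the expected total load that they have put on the copies extending $\sigma$ by the end of the round is at least
$$(1-\rho)\,\frac D8\cdot2^{T-t}\,4^h\,U .$$
There are $2^{T-t}$ such copies, each with total capacity $4^hU$. Given the run up to the end of round $t$, the string $y^*$ is uniform among the extensions of $\sigma$. So round $t$ adds at least $(1-\rho)D/8$ in expectation to the average congestion of the edges of $F^{y^*}$.

Summing over the rounds, the expected congestion is at least $(1-\rho)TD/8$. It is also at least $\rho M=\rho\,TD$. The larger of these two bounds is at least $TD/9$. The remaining properties were shown above.
\end{proof}

A randomized algorithm is a distribution over deterministic ones. So on some input in the support, its expected congestion is at least $TD/9$ while $\opt\le1$. It remains to choose the parameters. We can pad the network to exactly $n$ nodes by attaching leaves of capacity one to a core vertex of depth $0$. This does not affect the argument.

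\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\nu=\log n$, and set
$$K=\lfloor\log\nu\rfloor,\qquad P=\Big\lfloor\frac{\nu}{10\log\nu}\Big\rfloor,\qquad D=\min\{\lfloor\log d\rfloor,\,P\}.$$
Then $T\le\nu/10$, $h\le\nu/10$ and $M\le\nu^2$. The logarithm of the number of nodes is at most
$$1+2T+4h+P\log M\le1+0.8\,\nu\le\nu .$$
Groups have at most $d$ terminals, and all capacities and bandwidths are at most $M^P\le n$. Since $T=\Theta(\nu)$, we have $TD=\Theta(\nu\cdot\min\{\log d,\nu/\log\nu\})$.
\end{proof}

For the lower bound in Theorem~\ref{thm:equal}, take $P=D=1$ and $K=\lfloor\log n/10\rfloor$. All bandwidths and capacities then equal one, the network has at most $n$ nodes for large $n$, and $TD=\Omega(\log n)$.

\appendix

\section{The Greedy Algorithm for Small Groups}\label{app:greedy}

For completeness we prove the $O(\log n\log d)$ bound of~\cite{AA95} in our notation. As in \S\ref{sec:classes}, assume $\opt\le1$. Let $a=1+1/(4\ln d)$. Let $\ell_e$ be the current congestion of edge $e$, where we count every path bought, even if its group already uses $e$.

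On a request $(g,v)$, the algorithm considers only edges with $u_e\ge b_g$ and gives each of them the price $a^{\ell_e}b_g/u_e$. It buys a cheapest path from $v$ to an earlier terminal of $g$. For $0\le x\le1$ we have $a^x-1\le(a-1)x$. So the potential $\Psi=\sum_e a^{\ell_e}$ grows by at most $a-1$ times the price of this path.

Let $T_g^*$ be the tree of $g$ in an optimal solution. It uses only edges with $u_e\ge b_g$. Measure distances in $T_g^*$ by the \emph{final} prices, and let $W_g$ be its total length. Prices never decrease. So the price paid for $v$ is at most its distance in $T_g^*$ to the nearest earlier terminal.

Let $\Delta_j$ be the $j$th largest of these distances. The members with the $j$ largest distances, together with the source, are pairwise at distance at least $\Delta_j$. A tour of length $2W_g$ visits all $j+1$ of them, so $\Delta_j\le2W_g/(j+1)$. Hence the group pays at most $2W_g\ln d$ in total. Summing over the groups, the final potential satisfies
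$$\Psi-m\le(a-1)\cdot2\ln d\cdot\sum_e a^{\ell_e}\sum_{g:\,e\in T_g^*}\frac{b_g}{u_e}\le\frac{\Psi}{2}.$$
Thus $\Psi\le2m$, and every edge has $\ell_e\le\ln(2m)/\ln a=O(\log n\log d)$.

\end{document}
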